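\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bF}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mq}{\mathcal M^{(q)}_d}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\re}{Re}

\begin{document}

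\title[Ultrapowers of the $q$-Gaussian factors]{Ultrapowers of the $q$-Gaussian factors\\ near the bosonic and fermionic endpoints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there is a constant $q_0<1$ such that, for $q_0<|q|<1$ and for every finite number $d\geq2$ of generators, no ultrapower of the $q$-Gaussian factor is isomorphic to an ultrapower of a free group factor. This remains true after taking the free product with an arbitrary tracial von Neumann algebra. For each fixed $d\geq 2$, the $q$-Gaussian factors realize infinitely many first-order theories, both as $q\to1$ and as $q\to-1$.
\end{abstract}

\subjclass[2020]{Primary 46L10; Secondary 46L36, 46L54, 03C66}

\maketitle

\section{Introduction}

The $q$-commutation relations
\[
L_i^*L_j=\delta_{ij}I+qL_jL_i^*,\qquad 1\leq i,j\leq d,
\]
pass from the fermionic relations at $q=-1$, through the Cuntz relations at $q=0$, to the bosonic relations at $q=1$. For $q\in(-1,1)$, Bo\.zejko and Speicher \cite{BS1} realized them by creation operators on a deformed Fock space. We write $\cC^{(q)}_d$ for the $C^*$-algebra of these operators, and $\Mq$ for the $q$-Gaussian von Neumann algebra, which is generated by the operators $X_i=L_i+L_i^*$. Throughout, $d$ is finite and at least $2$.

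The algebra $\cM^{(0)}_d$ is the free group factor $L(\bF_d)$, and the basic question is how much of this survives when $q\neq0$. Many properties do survive. For all $q\in(-1,1)$, the algebra $\Mq$ is a non-injective \cite{No} and strongly solid \cite{Av} $\mathrm{II}_1$ factor \cite{Ri}. Kennedy and Nica \cite{KN} proved that $\cC^{(q)}_d$ is exact, so that $\Mq$ is weakly exact, and Kuzmin \cite{Ku} later identified $\cC^{(q)}_d$ with the extended Cuntz algebra. Guionnet and Shlyakhtenko \cite{GS} proved that $\Mq\cong L(\bF_d)$ when $|q|$ is small in terms of $d$. According to the recent preprint \cite{OA}, this last factor does not even depend on $d$.

With infinitely many generators the deformation is known to be non-trivial, by work of Caspers \cite{Ca} and of Ding and Yang \cite{DY}. Their proofs use the failure of the Akemann--Ostrand property, which holds for finite $d$ by \cite{S2,Ku}. The isomorphism problem for finite $d$ is recorded as open in \cite{DY}.

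The purpose of this paper is to separate $\Mq$ from the free group factors near both ends of the interval $(-1,1)$, for all $d$ at once. We do so for a relation which is much coarser than isomorphism.

\begin{defn}
Two tracial von Neumann algebras are \emph{elementarily equivalent} if some ultrapower of the first is isomorphic to some ultrapower of the second by a trace-preserving isomorphism. The ultrafilters may be on arbitrary sets.
\end{defn}

This amounts to having the same continuous first-order theory \cite{FHS}. A continuum of inequivalent McDuff factors was found in \cite{BCI}, and the first two inequivalent factors without property Gamma in \cite{CIK}. Our main result is as follows.

\begin{thm}\label{thm:main}
For every integer $m\geq1$ there is $q_m<1$ with the following property. Let $q_m<|q|<1$, let $d\geq2$, and let $\cQ$ be a tracial von Neumann algebra, possibly $\bC$. Then $\Mq*\cQ$ is not elementarily equivalent to $L(\bF_\infty)$, nor to any amplification of a factor $\cM^{(q')}_{d'}$ with $|q'|^{2m}d'<1$.
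\end{thm}

\begin{cor}\label{cor:free}
There is $q_0<1$ such that for $q_0<|q|<1$ and every $d\geq2$, the factor $\Mq$ is not elementarily equivalent to any interpolated free group factor $L(\bF_s)$, $1<s\leq\infty$. Moreover, no free product $\Mq*\cQ$ is isomorphic to one of these factors.
\end{cor}

\begin{cor}\label{cor:many}
Fix $d\geq2$. In every neighbourhood of $1$, and in every neighbourhood of $-1$, there are infinitely many values of $q$ for which the factors $\Mq$ are pairwise not elementarily equivalent.
\end{cor}

To prove Theorem \ref{thm:main}, we first isolate a configuration which is detected by ultrapowers and cannot occur in a free group factor. It consists of a family of unitaries which almost commute with each other but are uniformly non-amenable, and a second family which has a spectral gap and almost normalizes the first. The argument that excludes it is a quantitative version of Popa's spectral gap rigidity \cite{P2,P3}.

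We then find such a configuration using only $X_1$ and $X_2$. The first family has to be very large, and it comes from the free Lie algebra on two generators, or the free Lie superalgebra when $q<0$. In degree about $\log\frac1{1-|q|}$, this provides a large power of $\frac1{1-|q|}$ variables whose low moments are close to those of independent classical Gaussians.

There are five further sections. Section 2 reviews the background, and Section 3 proves the rigidity criterion, Theorem \ref{thm:criterion}. Section 4 establishes the spectral gap needed for the second family, and Section 5 constructs the first. The main results are deduced in Section 6.

\section{Review of background}

\subsection{The $q$-deformed Fock space}

For the facts in this subsection see \cite{BS1,BKS}. Let $H$ be a real Hilbert space with an orthonormal basis $(e_i)$, whose elements we call letters. The space $\cF_n$ is spanned over $\bC$ by the words of length $n$. The inner product of two words is a sum over the letter-preserving bijections between their positions, in which each crossing (that is, each inversion) contributes a factor $q$. This inner product is positive definite. It stays so if the factor for a crossing is any symmetric function of the two letters involved, with values in a compact subset of $(-1,1)$ \cite{BS2}.

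On $\cF=\bigoplus_n\cF_n$ we have the number operator $N$, and the operators $L_i$ and $R_i$ which adjoin $e_i$ on the left and on the right. Each of the two families satisfies the $q$-commutation relations, and
\begin{equation}\label{eq:LR}
[L_i,R_j]=0,\qquad [L_i^*,R_j]=\delta_{ij}q^N.
\end{equation}
When $q\leq0$ these operators are contractions.

The vacuum state $\tau$ is a faithful trace on the von Neumann algebra $\Gamma_q(H)$ generated by the $X_i$. Thus $\Mq=\Gamma_q(\bR^d)$. We identify $L^2(\Gamma_q(H))$ with $\cF$, so that each word is identified with a polynomial in the $X_i$, its Wick product. The adjoint operation reverses words, and right multiplication by $X_i$ is $R_i+R_i^*$. An isometry $U:H\to K$, applied letter by letter, gives a trace-preserving embedding $x\mapsto x^U$ of $\Gamma_q(H)$ in $\Gamma_q(K)$. Orthogonal projections give the trace-preserving conditional expectations in the same way. We denote by $\alpha_t$ and $\beta$ the automorphisms of $\Gamma_q(H\oplus H)$ induced by the rotation through the angle $t$ and by $1\oplus(-1)$.

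\subsection{Moments of four Wick products}

Let $\Delta_{n_1,\ldots,n_r}$ be the adjoint of the concatenation map $\cF_{n_1}\otimes\cdots\otimes\cF_{n_r}\to\cF_{n_1+\cdots+n_r}$. Then $\Delta_{i,j,l}=(\Delta_{i,j}\otimes I)\Delta_{i+j,l}$, and for a word $w$ of length $n$,
\begin{equation}\label{eq:split}
\Delta_{j,n-j}w=\sum_{S\subseteq\{1,\ldots,n\},\ |S|=j}q^{\#\{(a,b)\,:\,a<b,\ a\notin S,\ b\in S\}}\,w_S\otimes w_{S^c}.
\end{equation}

The trace of a product of words is a sum over the pairings of equal letters in which no pair lies inside one word, with a factor $q$ for each crossing \cite{EP}. For four words, group the pairings according to the numbers $n_{ij}=n_{ji}$ of pairs joining the $i$-th word to the $j$-th. For homogeneous $x_1,\ldots,x_4$ this gives
\begin{equation}\label{eq:four}
\tau(x_1x_2x_3x_4)=\sum_{(n_{ij})}q^{n_{13}n_{24}}\,T_{(n_{ij})},\qquad \sum_{j\neq i}n_{ij}=\deg x_i .
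\end{equation}
To form $T_{(n_{ij})}$, apply $\Delta_{n_{i,i-1},n_{i,i+2},n_{i,i+1}}$ to $x_i$, with indices modulo $4$. Then contract the tensor factor labelled $(i,j)$ against the one labelled $(j,i)$ by the form $(y,z)\mapsto\tau(yz)$. Indeed, these operations account for all crossings between two pairs having a word in common, and the only other crossings are those of a $13$-pair with a $24$-pair. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:fourbound}
|T_{(n_{ij})}|\leq\prod_{i=1}^4\|\Delta_{n_{i,i-1},n_{i,i+2},n_{i,i+1}}x_i\|.
\end{equation}

\subsection{Bimodules and deformations}

Let $\cN$ be a tracial von Neumann algebra. We call an $\cN$-bimodule \emph{coarse} if it embeds in a multiple of $L^2(\cN)\otimes L^2(\cN)$. A vector $\xi$ is \emph{subtracial} if $\|x\xi\|\leq\|x\|_2$ and $\|\xi x\|\leq\|x\|_2$ for all $x$.

\begin{defn}\label{def:deform}
Let $\cN$ be a $\mathrm{II}_1$ factor with separable predual. Suppose that $\cN$ is a subalgebra, with unit $p$, of a von Neumann algebra $\cP$ having a faithful normal finite trace $\tau$ with $\tau(p)=1$. Suppose that $\cP$ carries a continuous one-parameter automorphism group $(\alpha_t)$ and an automorphism $\beta$, all preserving $\tau$, such that $\beta|_\cN=\mathrm{id}$ and $\beta\alpha_t=\alpha_{-t}\beta$. Let $\cH_t$ be the bimodule $pL^2(\cP)\alpha_t(p)$ with $x\cdot\xi\cdot y=x\xi\alpha_t(y)$. We call this a \emph{deformation of order $m$} if both $\cH_{\pi/2}$ and the $m$-th tensor power over $\cN$ of $\cH_0\ominus L^2(\cN)$ are coarse.
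\end{defn}

The next proposition is essentially due to Avsec \cite{Av}.

\begin{prop}\label{prop:deform}
If $|q'|^{2m}d'<1$, then every amplification of $\cM^{(q')}_{d'}$ has a deformation of order $m$. The factor $L(\bF_\infty)$ has a deformation of every order.
\end{prop}

\begin{proof}
Amplification of bimodules preserves coarseness and tensor products. So it suffices to treat $\cN=\Gamma_{q'}(H)\subseteq\cP=\Gamma_{q'}(H\oplus H)$. For $q'=0$ and any $H$, we have $\cP=\cN*\alpha_{\pi/2}(\cN)$, and the decomposition into reduced words gives the result.

Now let $H=\bR^{d'}$. Suppose that the form $(x,y)\mapsto\langle x\cdot\zeta\cdot y,\zeta\rangle$ is Hilbert--Schmidt on $L^2(\cN)$. It then defines a normal functional on $\cN\bar\otimes\cN^{op}$, so $\zeta$ generates a coarse bimodule. If $\zeta$ is a word of length $l$ in $\cH_{\pi/2}$, then $n_{24}=0$ in the expansion \eqref{eq:four} of $\tau(\zeta^*x\zeta\alpha_{\pi/2}(y))$. The form therefore vanishes for $\deg x>2l$, and $\cH_{\pi/2}$ is coarse.

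Multiplication of $m$ copies of $\cP$ inside $\Gamma_{q'}(H\oplus H^m)$ embeds the $m$-th tensor power of $\cH_0\ominus L^2(\cN)$ isometrically in the closed span of the words having at least $m$ letters outside $H$. Let $\zeta$ be such a word, of length $l$, and let $x,y\in\cN$ be homogeneous with $\deg x=n>2l$. The expansion of $\tau(\zeta^*x\zeta y)$ has boundedly many non-zero terms, and in each of them $n_{13}\geq m$ and $n_{24}\geq n-2l$. The maps $\Delta_{i,j,i'}$ with $i,i'\leq l$ are bounded uniformly in $j$, since the creation operators are bounded. Hence
\[
|\tau(\zeta^*x\zeta y)|\leq C_\zeta|q'|^{m(n-2l)}\|x\|_2\|y\|_2,
\]
and this trace vanishes if $|\deg y-n|>2l$. As $\sum_n(d'|q'|^{2m})^n<\infty$, the form is Hilbert--Schmidt.
\end{proof}

We will also use Popa's theorem \cite{P1} that the ultrapower $\cN^\omega$ of a $\mathrm{II}_1$ factor with separable predual contains a Haar unitary which is free from $\cN$. Consequently $\cN^\omega$ contains an infinite free semicircular family $(s_i)$ which is free from $\cN$. The closed span of the spaces $\cN s_i\cN$ is an infinite multiple of $L^2(\cN)\otimes L^2(\cN)$. A subtracial vector in this span acts as the sum of a creation operator and an annihilation operator, both contractive \cite{S1}. We record the conclusion.

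\begin{lem}\label{lem:popa}
Every separable coarse $\cN$-bimodule embeds in $L^2(\cN^\omega)\ominus L^2(\cN)$ in such a way that subtracial vectors become operators of norm at most $2$.
\end{lem}

\section{A rigidity criterion}

The symbol $\E$ denotes an average. When the indices range over a finite set, it is the uniform average. Given finite families $(u_a)$ and $(w_j)$ of unitaries in $\cN$, and a vector $\xi$ in an $\cN$-bimodule, put
\[
\df(\xi)=\E_a\|u_a\xi-\xi u_a\|,\qquad \Psi\xi=\E_j\,w_j\xi w_j^*,
\]
\[
\Phi\xi=\tfrac12\xi+\tfrac14\E_a(u_a\xi u_a^*+u_a^*\xi u_a).
\]
Then $0\leq\Phi\leq I$ and $\E_a\|[u_a,\xi]\|^2=4\langle(I-\Phi)\xi,\xi\rangle$. It follows that
\begin{equation}\label{eq:smooth}
\|\Phi^n\xi-\xi\|\leq n\df(\xi),\qquad \df(\Phi^n\xi)^2\leq\E_a\|[u_a,\Phi^n\xi]\|^2\leq\frac4n\|\xi\|^2 .
\end{equation}

\begin{defn}\label{def:P}
For positive integers $m$ and $n$, put $\kappa=n^{-1/20}$ and $\gamma=n^{-1/(300m)}$. A tracial von Neumann algebra has \emph{property $P(m,n)$} if it contains finite families of unitaries $(u_a)$, $(w_j)$ and of contractions $(y_l)$ such that, with $x$ ranging over the unit ball,
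\begin{enumerate}
\item[(P1)] $\E_{a,b,j}\|[u_a,w_j^*u_bw_j]\|_2<n^{-5}$,
\item[(P2)] $\sup_x\min_l\|\Phi^nx-y_l\|_2<\kappa$,
\item[(P3)] $\sup_x\big(\|\Psi x-\tau(x)\|_2-(1-\gamma)\|x-\tau(x)\|_2\big)<n^{-5}$.
\end{enumerate}
\end{defn}

\begin{rem}\label{rem:ultra}
Unitaries and contractions in an ultrapower lift to families of unitaries and contractions. Each left-hand side above, computed in the ultrapower, is the limit of the corresponding quantities for the lifts. So an algebra has $P(m,n)$ if and only if any given ultrapower of it does. In particular, $P(m,n)$ is preserved by elementary equivalence.
\end{rem}

We first show that (P2) forces almost central elements of $p\cP p$ to lie near $\cN$.

\begin{lem}\label{lem:gap}
Let $m$ be even, let $\cN$ have a deformation of order $m$, and suppose that \textup{(P2)} holds in $\cN$.
\begin{enumerate}
\item A subtracial vector $\xi$ in a coarse bimodule satisfies $\|\xi\|\leq2\kappa+n\df(\xi)$.
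\item A contraction $x\in p\cP p$ satisfies $\|x-E_\cN(x)\|_2\leq4\big(2\kappa+mn\df(x)\big)^{1/m}$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{lem:popa} we may regard $\xi/2$ as a contraction in $\cN^\omega$, where (P2) holds with the same $y_l\in\cN$. Since $\Phi^n\xi\perp\cN$, we get $\|\Phi^n\xi\|\leq2\kappa$. Now (1) follows from \eqref{eq:smooth}.

Let $z\in p\cP p$ be a self-adjoint contraction orthogonal to $\cN$. The vector $z^{\otimes m}$ is subtracial, and $\df(z^{\otimes m})\leq m\df(z)$. The map $\phi(y)=E_\cN(zyz)$ is self-adjoint on $L^2(\cN)$, so Jensen's inequality gives
\[
\|z^{\otimes m}\|^2=\langle\phi^m(p),p\rangle\geq\langle\phi(p),p\rangle^m=\|z\|_2^{2m}.
\]
By (1), $\|z\|_2^m\leq2\kappa+mn\df(z)$. Applying this to the real and imaginary parts of $(x-E_\cN(x))/2$ gives (2).
\end{proof}

The proof of the next theorem doubles the parameter of the deformation repeatedly, as in \cite{P3}. The number of doublings is not under our control, and every one of them introduces an error. Condition (P3) is what allows the error to be repaired at each step.

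\begin{thm}\label{thm:criterion}
For every even $m$ there is $n_m$ such that no factor with a deformation of order $m$ has property $P(m,n)$ with $n\geq n_m$.
\end{thm}

\begin{proof}
Suppose that $\cN$ has both. Put
\[
\lambda=\gamma^{-5},\qquad\eta=2\lambda n^{-3/2},\qquad \nu=4\big(2\kappa+mn(2\eta+2n^{-2})\big)^{1/m}.
\]
For large $n$ we have $n\eta\leq\kappa$ and $\nu\leq4(3\kappa)^{1/m}\leq12\gamma^{15}$. Call $t$ \emph{good} if there is a finite family of contractions $\xi_i\in p\cP\alpha_t(p)\subseteq\cH_t$ such that
\[
\E_i\df(\xi_i)\leq\eta\qquad\text{and}\qquad\tau(h)\geq\tfrac12,\quad\text{where }h=(\E_i\,\xi_i^*\xi_i)^{1/2}.
\]
The single element $p\alpha_t(p)$ shows that all sufficiently small $t$ are good. On the other hand $\pi/2$ is not good, since Lemma \ref{lem:gap}(1) would give $\frac14\leq\E_i\|\xi_i\|_2^2\leq3\kappa$. We obtain a contradiction by showing that $2t$ is good whenever $t$ is.

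Given $(\xi_i)$ and $h$ as above, let $\zeta=\E_i\,\beta(\xi_i)^*\xi_i$. This is a contraction in the bimodule $\alpha_{-t}(p)L^2(\cP)\alpha_t(p)$, which we identify with $\cH_{2t}$ by means of $\alpha_t$. Put
\[
\zeta_j=\Phi^{n^3}(w_j\cdot\zeta\cdot w_j^*),\qquad \xi_j'=\Pi(\lambda\zeta_j),
\]
where $\Pi(z)=z\min(1,|z|^{-1})$. The map $\Pi$ is the nearest-point projection, for $\|\cdot\|_2$, onto the operator unit ball. So it is $1$-Lipschitz and commutes with multiplication by unitaries. By \eqref{eq:smooth}, $\df(\xi'_j)\leq\eta$. It remains to show that $h'=(\E_j\,{\xi'_j}^*\xi'_j)^{1/2}$ has trace at least $\frac12$.

The map $\Phi^{n^3}$ is the average of the conjugations by a random unitary $v$. This $v$ is a product of $n^3$ factors, each equal to $p$, $u_b$ or $u_b^*$ with $b$ uniformly distributed. Let $\xi_{i,v}=\xi_i\alpha_t(vw_j)^*$, where we suppress $j$. Then
\[
\zeta_j=\E_{i,v}\,\beta(\xi_{i,v})^*\xi_{i,v}.
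\]
We compare $|\zeta_j|$ with the positive contraction
\[
c_j=\E_{i,v}\,\xi_{i,v}^*\xi_{i,v}=\E_v\,\alpha_t(vw_j)h^2\alpha_t(vw_j)^*.
\]
If $(i',v')$ is an independent copy of $(i,v)$, then
\[
\zeta_j^*\zeta_j-c_j^2=\E\,\xi_{i,v}^*(\beta(x)-x)\xi_{i',v'},\qquad x=\xi_i\,\alpha_t(w_j^*v^*v'w_j)\,\xi_{i'}^*\in p\cP p.
\]
By the Leibniz rule and (P1), the mean of $\df(x)$ over all the indices is at most $2\eta+2n^{-2}$. Since $\beta$ fixes $\cN$, Lemma \ref{lem:gap}(2) and concavity give
\[
\E_j\|\zeta_j^*\zeta_j-c_j^2\|_2\leq2\nu .
\]
Now ${\xi'_j}^*\xi'_j=\min(1,\lambda^2\zeta_j^*\zeta_j)$. Lipschitz functions act on self-adjoint elements with the same Lipschitz constant for $\|\cdot\|_2$. Also $\min(1,\lambda^2s^2)\geq s^{1/2}-\lambda^{-1/2}$ on $[0,1]$. Therefore
\[
(h')^2+e\geq\E_j\,c_j^{1/2}\quad\text{for some }e\geq0\text{ with }\tau(e)\leq2\lambda^2\nu+\lambda^{-1/2}=O(\gamma^{5/2}).
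\]
Let $g=\E_j\,\alpha_t(w_j)h\alpha_t(w_j)^*$. The square root is operator concave, so $\E_jc_j^{1/2}\geq\E_v\,\alpha_t(v)g\alpha_t(v)^*$. Take square roots again, and use the Powers--St\o rmer inequality to remove $e$. Since $s^{1/2}\geq s+\frac12(s-s^2)$ on $[0,1]$, we obtain, with $\mu=\tau(h)=\tau(g)$,
\begin{equation}\label{eq:mass}
\tau(h')\geq\tau(g^{1/2})-O(\gamma^{5/4})\geq\mu+\tfrac12(\mu-\|g\|_2^2)-O(\gamma^{5/4}).
\end{equation}

The contraction $\alpha_{-t}(h^2)\in p\cP p$ has $\df(\alpha_{-t}(h^2))\leq2\eta$, so it is within $\nu$ of its expectation onto $\cN$. By Powers--St\o rmer, $\alpha_{-t}(h)$ is within $\nu^{1/2}$ of $\cN$. Apply (P3) to the positive contraction $E_\cN(\alpha_{-t}(h))$, whose trace is $\mu$ and whose variance is at most $\mu-\mu^2$. This gives
\[
\|g\|_2^2\leq\mu^2+(1-\gamma)(\mu-\mu^2)+2(\nu^{1/2}+n^{-5}).
\]
Substituting in \eqref{eq:mass} and using $\frac12\leq\mu\leq1$, we find
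\[
\tau(h')\geq\mu+\tfrac\gamma2\mu(1-\mu)-O(\gamma^{5/4})\geq\tfrac12+\tfrac\gamma8-O(\gamma^{5/4}).
\]
The implied constants are absolute, so $\tau(h')\geq\frac12$ when $n$ is large.
\end{proof}

\section{A spectral gap for the generators}

From now on we write $\eps=1-|q|$ and fix $\theta\in(0,\frac12)$. We assume that $\eps$ is sufficiently small in terms of $\theta$. The positive constants $c$ and $C$ may depend on $\theta$, but never on $q$ or $d$.

For $i=1,2$, put $Y_i=X_i$ if $q>0$, and $Y_i=\eps^{-1/2}(X_i^2-1)$ if $q<0$. Let $K_i$ be the self-adjoint operator $y\mapsto[Y_i,y]$ on $\cF=L^2(\Mq)$. We write $\|T\|_{(n)}$ for the norm of the restriction of an operator $T$ to $\cF_n$.

\begin{prop}\label{prop:poincare}
The operators $K_i$ change degrees by at most $2$, and $\|K_i\|_{(n)}\leq C\eps^{1/2}(n+1)$. Moreover,
\[
\|K_1y\|^2+\|K_2y\|^2\geq\eps^{1+5\theta}\|y-\tau(y)\|^2,\qquad y\in\cF.
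\]
\end{prop}

We treat the two signs together. If $q>0$, put $r=1$, $A_i=L_i$, $A_i'=R_i$ and $D_i=0$. If $q<0$, put $r=2$ and
\[
A_i=\eps^{-1/2}L_i^2,\qquad A_i'=\eps^{-1/2}R_i^2,\qquad D_i=\eps^{1/2}(L_iL_i^*-R_iR_i^*).
\]
In both cases $B_i=A_i-A_i'$ raises degrees by $r$, and $K_i=B_i+B_i^*+D_i$. Put
\[
s_n=1-|q|^{rn},\qquad\omega_n=\min\big(1,(\eps(n+1))^{1/2}\big).
\]
In this section, sums over $i$ and $j$ run over $\{1,2\}$.

\begin{lem}\label{lem:BD}
The following hold for $n\geq1$.
\begin{enumerate}
\item $\sum_i[B_i^*,B_i]\geq\max(2s_n-8\eps,\,s_n/2)$ on $\cF_n$.
\item $\|\sum_iB_iB_i^*\|_{(n)}\leq\min(\eps n^2+C\eps n,\,4/\eps)$.
\item $\|D_i\|_{(n)}\leq C\eps^{1/2}\omega_n$ and $\|[D_i,B_i]\|_{(n)}\leq C\eps\omega_n$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\varrho=q^{r^2}\in(0,1)$. The commutation relations and \eqref{eq:LR} give
\[
A_i^*A_j=\delta_{ij}(I+E_i)+\varrho A_jA_i^*,\qquad[A_i^*,A_j']=\delta_{ij}(q^{rN}+F_i),
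\]
together with the mirror images of these formulas. Here $E_i=F_i=0$ if $q>0$, while $E_i=q\eps L_iL_i^*\leq0$ and $F_i=\eps R_iq^NL_i^*$ if $q<0$. Hence on $\cF_n$,
\begin{equation}\label{eq:BB}
[B_i^*,B_j]=\delta_{ij}(2s_n+G_i)-(1-\varrho)(A_jA_i^*+A_j'{A_i'}^*),
\end{equation}
where $G_i=E_i+E_i'-F_i-F_i^*$ has norm at most $4\eps$.

We use two elementary facts about operators $T_i$ which raise degrees by $r$:
\[
\Big\|\sum_iT_iT_i^*\Big\|_{(n+r)}=\big\|(T_i^*T_j)_{i,j}\big\|_{(n)},\qquad\big\|(T_jT_i^*)_{i,j}\big\|_{(n)}\leq\Big\|\sum_iT_iT_i^*\Big\|_{(n)}.
\]
The second holds because $|\sum\langle T_i^*y_j,T_j^*y_i\rangle|\leq\sum\|T_i^*y_j\|^2$. They show that $a_n=\|\sum A_iA_i^*\|_{(n)}$ satisfies $a_{n+r}\leq1+\varrho a_n$. Since $a_n=0$ for $n<r$, we get
\begin{equation}\label{eq:an}
(1-\varrho)a_n\leq1-\varrho^{\lfloor n/r\rfloor}\leq s_n ,
\end{equation}
and likewise for the $A_i'$.

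By \eqref{eq:BB} and \eqref{eq:an}, $\sum[B_i^*,B_i]\geq2s_n+G_1+G_2$. This proves (1), except for the bound $s_n/2$ when $q<0$ and $n\leq2$. On $\cF_1$ the $A_i^*$ and ${A_i'}^*$ vanish and $\|G_1+G_2\|_{(1)}\leq4\eps$, which gives the lower bound $4s_1-4\eps$. On $\cF_2$ the span of $e_1\otimes e_1$ and $e_2\otimes e_2$ is reducing, and $G_i=O(\eps^2)$ there. On its complement the $A_i^*$ and ${A_i'}^*$ vanish, which gives the lower bound $4s_2-8\eps$. As $s_1\sim2\eps$ and $s_2\sim4\eps$, all these bounds suffice.

Since $(A_i^*A_j)_{i,j}\geq0$, we have $(A_jA_i^*)_{i,j}\geq-\varrho^{-1}$, and likewise for the $A_i'$. So \eqref{eq:BB} shows that $b_n=\|\sum B_iB_i^*\|_{(n)}$ satisfies
\[
b_{n+r}\leq b_n+2s_n+C\eps\leq b_n+2r\eps n+C\eps .
\]
Summing gives the first bound in (2). The second follows from \eqref{eq:an}.

For (3), let $q<0$ and drop the index $i$. The operator $T=L-R(-1)^N$ satisfies
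\[
T^*T+TT^*=2(I-|q|^N)+\eps(LL^*+RR^*),
\]
so $\|T\|_{(n)}\leq C\omega_n$. This gives the bound for $D$. By \eqref{eq:an} we have $\|L^2\|_{(n)}\leq C\omega_n$, and hence also $\|LR\|_{(n)}\leq C\omega_n$. Finally, $[D,B]$ is a signed sum of the operators
\[
[LL^*,L^2]=\eps L^2-(1-q^2)L^3L^*,\qquad[LL^*,R^2]=\eps LRq^N
\]
and their mirror images.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:poincare}]
The norm bound follows from Lemma \ref{lem:BD}(2) and (3). For the gap, we may assume that $y=\sum_{n\geq1}y_n$ is a finite sum with $y_n\in\cF_n$. Let $n_0$ be a large constant, let $n_1=\eps^{\theta-1}$, and define weights
\[
h_n=\min\big(\max(n,n_0),n_1\big)^{\theta-1}.
\]
We estimate in two ways the quantity
\[
V=\sum_{i,n}h_n\re\big\langle(K_iy)_n,\ B_iy_{n-r}-B_i^*y_{n+r}\big\rangle .
\]
Since $h_n^2\min(\eps n^2,1/\eps)\leq\eps^{1-4\theta}$, Lemma \ref{lem:BD}(2) gives
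\begin{equation}\label{eq:Vupper}
V\leq C\eps^{1/2-2\theta}\|y\|\Big(\sum_i\|K_iy\|^2\Big)^{1/2}.
\end{equation}

On the other hand, expanding $K_i$ gives $V=V_1+V_2$, where
\begin{align*}
V_1&=\sum_{i,n}\Big(h_{n+r}\langle[B_i^*,B_i]y_n,y_n\rangle-(h_{n-r}-h_{n+r})\|B_i^*y_n\|^2\Big),\\
V_2&=\sum_{i,n}\re\big\langle y_{n+r},(h_{n+r}D_iB_i-h_nB_iD_i)y_n\big\rangle .
\end{align*}
We claim that $V_1\geq\theta\sum h_{n+r}s_n\|y_n\|^2$. For the terms with $h_{n-r}=h_{n+r}$, this follows from Lemma \ref{lem:BD}(1). For the other terms we have $n_0-r<n<n_1+r$ and
\[
\frac{h_{n-r}}{h_{n+r}}-1\leq(1-\theta)\frac{2r}{n-r}.
\]
By Lemma \ref{lem:BD}(1) and (2), the coefficient of $h_{n+r}\|y_n\|^2$ is then at least
\[
2s_n-8\eps-(1-\theta)\frac{2r}{n-r}(\eps n^2+C\eps n)=2r\eps n\big(\theta-O(\eps^\theta+n_0^{-1})\big).
\]
This exceeds $\theta s_n$ if $n_0$ is large enough, which proves the claim.

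Next, $|h_{n+r}-h_n|\leq Ch_n/n$. So Lemma \ref{lem:BD}(2) and (3) give
\[
\|h_{n+r}D_iB_i-h_nB_iD_i\|_{(n)}\leq Ch_n\eps\omega_n\leq C\eps^{1/2}h_ns_n .
\]
Consecutive values of $h_n$, and of $s_n$, have bounded ratios. Hence $|V_2|\leq V_1/2$. Since $h_{n+r}s_n\geq c\eps$ for all $n\geq1$, we conclude that $V\geq c\eps\|y\|^2$. Comparison with \eqref{eq:Vupper} yields $\sum\|K_iy\|^2\geq c\eps^{1+4\theta}\|y\|^2$.
\end{proof}

\section{Construction of the almost commuting family}

In this section we take $d=2$, so that $\dim\cF_n=2^n$. Let $k$ be the least even integer with $2^k\geq\eps^{-3}$. The notation $x\lesssim y$ means $x\leq k^Cy$. Note that $k$ is of order $\log(1/\eps)$.

\subsection{Almost primitive vectors}

Consider the positive operator
\[
\Sigma_n=\sum_{j=0}^n\Delta_{j,n-j}^*\Delta_{j,n-j}\in B(\cF_n).
\]
By \eqref{eq:split}, its matrix entries in the basis of words are polynomials in $q$ with non-negative coefficients. In particular, they also make sense at $q=\pm1$. For the facts about free Lie algebras used below, see \cite{Re}.

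\begin{lem}\label{lem:trace}
We have $\Tr\Sigma_n\leq C(n+1)^42^n$ for all $q\in[-1,1]$.
\end{lem}

\begin{proof}
It suffices to take $q=1$. Then \eqref{eq:split} is the coproduct of the enveloping algebra of the free Lie algebra, and $\Sigma_n$ multiplies a symmetrized product of $l$ Lie elements by $2^l$. Let $d_j\leq2^j$ be the dimension of the space of Lie elements of degree $j$. The Poincar\'e--Birkhoff--Witt theorem gives
\[
\sum_nz^n\Tr\Sigma_n=\prod_j(1-2z^j)^{-d_j},\qquad\prod_j(1-z^j)^{-d_j}=(1-2z)^{-1}.
\]
For $0<z<\frac12$ and $j\geq2$, we have $(1-z^j)^2/(1-2z^j)\leq1+2\cdot4^{-j}$. As $d_1=2$, the first product is at most $C(1-2z)^{-4}$. Now take $2z=1-1/(n+2)$.
\end{proof}

Define operators $\Lambda_n$ on $\cF_n$ by $\Lambda_1=I$ and
\[
\Lambda_{n+1}(e\otimes y)=e\otimes\Lambda_ny-q^n(\Lambda_ny)\otimes e ,
\]
where $e$ is a letter. The identity in the next lemma is a form of the known expansion of the number operator in iterated $q$-commutators; see \cite{Za,MPS}. The continuity argument for positivity is also borrowed from \cite{Za}.

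\begin{lem}\label{lem:dynkin}
For all $q\in(-1,1)$ we have $0\leq\Lambda_n\leq nI$, and
\begin{equation}\label{eq:number}
\sum_{j=1}^n\Delta_{j,n-j}^*(\Lambda_j\otimes I)\Delta_{j,n-j}=nI .
\end{equation}
\end{lem}

\begin{proof}
Call the left-hand side $N_n$, and compute $N_{n+1}(e\otimes y)$ from \eqref{eq:split}. A splitting $y'\otimes y''$ of $y$ with $\deg y'=j\geq1$ contributes, apart from its own coefficient,
\[
\Lambda_{j+1}(e\otimes y')\otimes y''+q^j(\Lambda_jy')\otimes e\otimes y''=e\otimes(\Lambda_jy')\otimes y''.
\]
The splitting with $j=0$ contributes $e\otimes y$. So $N_{n+1}=I+I\otimes N_n$, and \eqref{eq:number} follows.

By induction, \eqref{eq:number} shows that $\Lambda_n$ is self-adjoint. It is invertible, because $\Lambda_{n+1}=(I-q^n\sigma)(I\otimes\Lambda_n)$, where $\sigma$ is a cyclic permutation of the tensor factors. Its eigenvalues are thus real, non-zero and continuous in $q$. They equal $1$ at $q=0$, so they are positive. Every term in \eqref{eq:number} is now positive, and the last term is $\Lambda_n$.
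\end{proof}

\begin{prop}\label{prop:primitive}
There is a subspace of $\cF_k$, closed under adjoints and of dimension at least $2^k/(4k)$, on which $\sum_{0<j<k}\|\Delta_{j,k-j}x\|^2\leq\eps k^{10}\|x\|^2$.
\end{prop}

\begin{proof}
The functions
\[
f(q)=2^{-k}\Tr\Lambda_k,\qquad g(q)=2^{-k}\Tr\big((\Sigma_k-2I)\Lambda_k\big),
\]
with $k$ held fixed, are polynomials of degree at most $k^2$. By Lemmas \ref{lem:trace} and \ref{lem:dynkin}, they are bounded by $Ck^5$ on $[-1,1]$. By A.~A.~Markov's inequality, which states that $\|P'\|_\infty\leq(\deg P)^2\|P\|_\infty$ on $[-1,1]$, their derivatives are bounded there by $Ck^9$.

At $q=1$ the range of $\Lambda_k$ is spanned by iterated commutators, and at $q=-1$ by iterated supercommutators. These are primitive, that is, annihilated by $\Delta_{j,k-j}$ for $0<j<k$. So $g(\pm1)=0$.

At $q=1$, the map $\Lambda_k/k$ is the Dynkin idempotent onto the Lie elements. By Witt's formula, the trace of $\Lambda_k$ over an alphabet of any size $s$ is $\sum_{l\mid k}\mu(k/l)s^l$, where $\mu$ is the M\"obius function. The term $s^l$ comes from the permutations with $l$ cycles. Passing to $q=-1$ multiplies each permutation by its sign, and hence multiplies this term by $(-1)^{k-l}$. So $f(\pm1)=1+O(2^{-k/2})$.

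At our value of $q$ we therefore have $f(q)\geq\frac12$ and $g(q)\leq C\eps k^9$. Let $P$ be the spectral projection of the positive operator $\Sigma_k-2I$ for the interval $[0,\eps k^{10}]$. Then $\Tr((I-P)\Lambda_k)\leq C2^k/k$, and so
\[
k\operatorname{rank}P\geq\Tr(P\Lambda_k)\geq2^k/4 .
\]
The range of $P$ is closed under adjoints, since $\Sigma_k$ commutes with the adjoint operation.
\end{proof}

To apply \eqref{eq:fourbound}, we must also control splittings into three parts. For $j\leq2k$, let $\cG_j$ be the spectral subspace of $\Sigma_j$ for $[0,k^{10}]$. By Lemma \ref{lem:trace}, its codimension is at most $Ck^{-6}2^j$. Call $y\in\cF_n$, where $n\leq2k$, \emph{tame} if $\Delta_{j,n-j}y\in\cG_j\otimes\cF_{n-j}$ for all $0\leq j\leq n$. The tame vectors form a subspace of codimension at most $Ck^{-5}2^n$, and they satisfy
\begin{equation}\label{eq:tame}
\|\Delta_{i,j,l}y\|\leq k^5\|\Delta_{i+j,l}y\|\leq k^{10}\|y\|.
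\end{equation}

Put $l_0=\lceil1/\theta\rceil$. Inside the subspace of Proposition \ref{prop:primitive}, impose on both $x$ and $x^*$ the following condition:
\begin{equation}\label{eq:cond}
\text{every homogeneous component of }K_{i_1}\cdots K_{i_l}x,\ 0\leq l\leq2l_0,\text{ is tame.}
\end{equation}
This involves boundedly many linear maps, each into a space of degree at most $k+4l_0$. So it costs at most $Ck^{-5}2^k$ dimensions. The remaining subspace is closed under adjoints, and its dimension is $D\geq\eps^{-2}$. We fix an orthonormal basis $Z_1,\ldots,Z_D$ of it consisting of self-adjoint elements. By \eqref{eq:tame} and Proposition \ref{prop:primitive},
\begin{equation}\label{eq:small}
\|\Delta_{i,j,l}Z_a\|\lesssim\eps^{1/2}\quad\text{if at least two of $i,j,l$ are non-zero.}
\end{equation}

\begin{prop}\label{prop:moments}
The family $(Z_a)$ has the following properties.
\begin{enumerate}
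\item $\|Z_a\|_4\lesssim1$.
\item $\E_a\|[Z_a,y]\|_2^2\lesssim\eps^{1/2}\|y\|_2^2$ for every tame $y$.
\item If $U,V:\bR^2\to H$ are isometries with $V^*U=\lambda I$, then $\|\E_aZ_a^UZ_a^V-\lambda^k\|_2\lesssim\eps$.
\end{enumerate}
\end{prop}

\begin{proof}
In every use of \eqref{eq:four} below, the number of terms is $\lesssim1$. So (1) follows from \eqref{eq:fourbound} and \eqref{eq:tame}.

For (2), expand each of the traces in
\[
\|[Z_a,y]\|_2^2=\tau(y^*Z_aZ_ay)+\tau(Z_ay^*yZ_a)-2\tau(y^*Z_ayZ_a).
\]
The terms in which some copy of $Z_a$ is properly split are $\lesssim\eps^{1/2}\|y\|_2^2$, by \eqref{eq:tame} and \eqref{eq:small}. The terms in which the two copies are paired with each other add up to $2(1-q^{k\deg y})\|y\|_2^2$. This is $\lesssim\eps\|y\|_2^2$, because $k$ is even. In each remaining term, one copy of $Z_a$ is contracted against a tensor factor of a splitting of $y$, and the other against a tensor factor of a splitting of $y^*$. By Bessel's inequality, the mean of such a term over $a$ is $\lesssim D^{-1}\|y\|_2^2$.

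The square of the norm in (3) is $\E_{a,b}\,\tau(Z_b^VZ_b^UZ_a^UZ_a^V)-\lambda^{2k}$. The four degrees are equal, so $n_{12}=n_{34}$, $n_{13}=n_{24}$ and $n_{14}=n_{23}$. Thus either all four vectors are properly split, or none of them is. Terms of the first kind are $\lesssim\eps^2$ by \eqref{eq:small}. There are three terms of the second kind. One equals $\lambda^{2k}$, and the other two have modulus at most $\delta_{ab}$, whose mean is $D^{-1}\leq\eps^2$.
\end{proof}

\subsection{Relative creation operators}

Let $\cA$ be the unital $C^*$-algebra generated by $X_1$ and $X_2$. Adjoin primed letters $e_1',e_2'$, and let $\widetilde\cF$ and $\widetilde\cA\supseteq\cA$ be the resulting Fock space and $C^*$-algebra. Let $E:\widetilde\cA\to\cA$ be the conditional expectation. For a finite sum $y=\sum xX_i'z$, with coefficients $x,z\in\cA$, put $y^+=\sum xL_i'z$. This is the part of $y$ which increases the number of primed letters. We will also adjoin doubly primed letters, and write $y''=\sum xX_i''z$.

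The next lemma is a version with coefficients in $\cA$ of the bound $\|L_i\|^2\leq1/\eps$ from \cite{BS1,BS2}.

\begin{lem}\label{lem:creation}
For elements $y_1,\ldots,y_s$ of the above form, the following inequality holds between operator matrices over $B(\widetilde\cF)$:
\[
\big((y_i^+)^*y_j^+\big)_{i,j}\leq\eps^{-1}\big(E(y_i^*y_j)\big)_{i,j}.
\]
\end{lem}

\begin{proof}
Let $\iota_j$ be the linear map which doubly primes the $j$-th primed letter of a word, counted from the left. We may assume that the coefficients of the $y_i$ are polynomials. For finite sums of words $\zeta_i\in\widetilde\cF$, we then have
\[
\iota_1\Big(\sum y_i^+\zeta_i\Big)=\sum y_i''\zeta_i,\qquad\Big\|\sum y_i''\zeta_i\Big\|^2=\sum\langle E(y_i^*y_j)\zeta_j,\zeta_i\rangle .
\]
So it suffices to prove that $\|v\|^2\leq\eps^{-1}\|\iota_1v\|^2$ for $v$ in the span $W$ of the words having a given length and a given number $l\geq1$ of primed letters.

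For $s,t\in(-1,1)$ with $t\neq0$, define an inner product $\langle\cdot,\cdot\rangle_{s,t}$ on $\sum_{j\leq l}\iota_jW$ as in Section 2.1, with the following factors. A crossing of two primed letters has the factor $s$. A crossing of a primed letter with the doubly primed letter has the factor $t$. All other crossings have the factor $q$. Let $P_{s,t}$ be the orthogonal projection onto $\iota_1W$, and define $T_j:W\to W$ by
\[
P_{s,t}\,\iota_j=t^{j-1}\iota_1T_j .
\]

The map $T_j$ does not depend on $t$. Indeed, in every bijection contributing to $\langle\iota_jv,\iota_1w\rangle_{s,t}$, the doubly primed letter crosses exactly $j-1$ primed letters.

It does not depend on $s$ either. The space $\iota_1W$ is spanned by the words which begin with some unprimed letters followed by the doubly primed letter. By positive definiteness, a vector is orthogonal to $\iota_1W$ exactly when it is annihilated by all products $(L_i'')^*L_{i_1}^*\cdots L_{i_r}^*$. The formulas for these annihilation operators do not involve $s$.

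Now take $s=0$. The only bijections contributing to $\langle\iota_jv,\iota_jw\rangle_{0,t}$ are those which preserve the order of the $l$ marked letters. So $\|v\|_*=\|\iota_jv\|_{0,t}$ is a norm on $W$ which is independent of $j$ and $t$. Hence $|t|^{j-1}\|T_jv\|_*\leq\|v\|_*$. Letting $t\to1$ shows that $T_j$ is a contraction for this norm. Therefore $T=\sum_jq^{j-1}T_j$ has spectral radius at most $1/\eps$.

Finally take $s=t=q$. Sorting the bijections according to the partner of the first primed letter of $w$, we obtain
\[
\langle v,w\rangle=\sum_j\langle\iota_jv,\iota_1w\rangle=\langle\iota_1Tv,\iota_1w\rangle .
\]
So $T$ is self-adjoint for the inner product $\langle\iota_1\cdot,\iota_1\cdot\rangle$, and its norm for this inner product equals its spectral radius. The required inequality follows.
\end{proof}

\subsection{Non-amenability}

Although the $Z_a$ almost commute, we now show that they have no almost central vectors in a coarse bimodule. For a large number of actual $q$-Gaussian generators, this would follow from the row and column estimates for creation operators, as in \cite{No}. In our case a small rotation makes Lemma \ref{lem:creation} available in their place. The use of a rotation is suggested by the Maurey--Pisier proof of Gaussian concentration.

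\begin{prop}\label{prop:nonamen}
Let $\xi$ be a subtracial vector in a representation of $\cA\otimes_{\min}\cA^{op}$, and put $\delta^2=\E_a\|Z_a\xi-\xi Z_a\|^2$. Then $\|\xi\|^4\lesssim\delta+\eps^{1/2}$.
\end{prop}

\begin{proof}
Put $t^2=\delta+\eps^{1/2}$. We may assume that $0<t\leq1$. Let $\alpha_s$ rotate the unprimed letters towards the primed ones, and let $S_a=\frac{d}{ds}\alpha_s(Z_a)|_{s=0}$. Then
\[
\|S_a\|_2^2=k,\qquad\|\alpha_t(Z_a)-Z_a-tS_a\|_2\leq k^2t^2,\qquad S_a=\ell_a+\ell_a^*,
\]
where $\ell_a=S_a^+$.

Apply Proposition \ref{prop:moments}(3) to two rotations through angles $s$ and $s'$. If both are towards the primed letters, then $\lambda=\cos(s-s')$. If the first is towards the doubly primed letters, then $\lambda=\cos s\cos s'$. In either case the element being estimated is a trigonometric polynomial of degree at most $k$ in each angle. Differentiating at $0$ and using Bernstein's inequality, we get
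\begin{equation}\label{eq:S}
\|\E S_aZ_a\|_2=\|\E S_a''Z_a\|_2\lesssim\eps,\qquad\|\E S_a^2-k\|_2\lesssim\eps,\qquad\|\E S_a''S_a\|_2\lesssim\eps .
\end{equation}

Compose the vector functional of $\xi$ with $(E\circ\alpha_{-t})\otimes\mathrm{id}$. Extend the result to a positive functional on $B(\widetilde\cF)\otimes_{\min}\cA^{op}$, and denote its GNS vector again by $\xi$. This vector has the same norm as before, $\|y\xi\|\leq\|y\|_2$ for $y\in\widetilde\cA$, and $\E\|\alpha_t(Z_a)\xi-\xi Z_a\|^2=\delta^2$. So if we put
\[
T_a=Z_a+tS_a,\qquad\eta_a=T_a\xi-\xi Z_a,
\]
then $(\E\|\eta_a\|^2)^{1/2}\lesssim t^2$.

Let $G_{ab}=E(S_aS_b)$. For any $z_a\in\widetilde\cA$, Lemma \ref{lem:creation} gives
\[
\|\E\,\ell_az_a\xi\|^2\leq\eps^{-1}\E_{a,b}\,\tau(z_a^*G_{ab}z_b)=\eps^{-1}\|\E S_a''z_a\|_2^2 .
\]
By \eqref{eq:S},
\begin{equation}\label{eq:ell}
\|\E\,\ell_aZ_a\xi\|+\|\E\,\ell_aS_a\xi\|\lesssim\eps^{1/2}.
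\end{equation}
Next apply Lemma \ref{lem:creation} twice, the second time to the elements $\sum_b(G^{1/2})_{ab}S_b$. This gives
\begin{align*}
\|\E\,\ell_a^2\xi\|^2&\leq\eps^{-1}\E_{a,b}\langle\ell_a^*G_{ab}\ell_b\xi,\xi\rangle\\
&\leq\eps^{-2}\E_{a,b}\,\tau(S_aG_{ab}S_b)=\eps^{-2}\|\E S_a''S_a\|_2^2\lesssim1 .
\end{align*}
Since $\ell_a\ell_a^*=\ell_aS_a-\ell_a^2$, it follows that $\E\|\ell_a^*\xi\|^2\lesssim1$. As $\ell_a=S_a-\ell_a^*$, also $\E\|\ell_a\xi\|^2\lesssim1$.

The operator $\ell_a$ commutes with the right action, and $Z_a$ is self-adjoint. Therefore
\[
\langle S_aT_a\xi,\xi\rangle=2\re\langle\ell_aT_a\xi,\xi\rangle+\langle\eta_a,\ell_a\xi\rangle-\langle\ell_a^*\xi,\eta_a\rangle .
\]
Average over $a$. By \eqref{eq:ell} and the preceding bounds, the right-hand side has modulus $\lesssim t^2$. By \eqref{eq:S}, the left-hand side differs from $tk\|\xi\|^2$ by an amount $\lesssim\eps$. Hence $\|\xi\|^2\lesssim t$.
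\end{proof}

\section{Proof of the main results}

\begin{thm}\label{thm:P}
Fix $m$, and put $n=\lceil\eps^{-1/30}\rceil$. If $\eps$ is sufficiently small in terms of $m$, then $\Mq*\cQ$ has property $P(m,n)$ for every $d\geq2$ and every tracial von Neumann algebra $\cQ$.
\end{thm}

\begin{proof}
Take $\theta=10^{-5}/m$, so that $\eps^{7\theta}\geq\gamma$. Write $\cM=\Mq$ and regard $\cA$ as a subalgebra of $\cM$. Recall that $L^2(\cM*\cQ)\ominus L^2(\cM)$ is a coarse $\cM$-bimodule. Put
\[
u_a=\exp(\mathrm in^{-1/4}Z_a)\in\cA .
\]

We begin with (P2). For a subtracial vector $\xi$, Taylor's formula gives
\[
\|[Z_a,\xi]\|\leq n^{1/4}\|[u_a,\xi]\|+n^{-1/4}\|Z_a\|_4^2 .
\]
By Propositions \ref{prop:moments}(1) and \ref{prop:nonamen}, a subtracial vector in a representation of $\cA\otimes_{\min}\cA^{op}$ therefore satisfies
\begin{equation}\label{eq:final}
\E_a\|[u_a,\xi]\|^2\leq4/n\quad\Longrightarrow\quad\|\xi\|\leq n^{-1/18}.
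\end{equation}

Suppose that the image under $\Phi^n$ of the unit ball of $\cM$ contains an infinite $3n^{-1/18}$-separated sequence. Pass to a weakly convergent subsequence and halve the differences of consecutive terms. This gives a weakly null sequence $(z_i)$ in the same image, with $\|z_i\|_2\geq\frac32n^{-1/18}$. A limit point of the vector functionals of the $z_i$ vanishes on the compact operators. The algebra $\cC^{(q)}_d$ is nuclear \cite{Ku}, and by \eqref{eq:LR} it commutes with the right action of $\cA$ modulo the compact operators. So, as in \cite{S2}, the limit functional is continuous on $\cA\otimes_{\min}\cA^{op}$. Its GNS vector is subtracial, and by \eqref{eq:smooth} it contradicts \eqref{eq:final}.

The image thus has a finite $3n^{-1/18}$-net $(y_l)$ consisting of contractions. If $x\in\cM*\cQ$ is a contraction, then \eqref{eq:final} also gives $\|\Phi^n(x-E_\cM(x))\|_2\leq2n^{-1/18}$. Since $5n^{-1/18}<\kappa$, this proves (P2).

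To obtain the $w_j$, take independent real Brownian motions $b_1,b_2$, and let $w(s)$ be the unitary solution in $\cM$ of
\[
dw=\mathrm i\sum_iY_iw\,db_i-\tfrac12\sum_iY_i^2w\,ds,\qquad w(0)=1 .
\]
By It\^o's formula,
\begin{equation}\label{eq:ito}
d(w^*xw)=-\mathrm i\sum_iw^*(K_ix)w\,db_i-\tfrac12\sum_iw^*(K_i^2x)w\,ds .
\end{equation}
From now on let $s=\eps^{\theta-1}$ and $w=w(s)$. The map $x\mapsto\E\,w^*xw$ on $L^2(\cM)$ equals $\exp(-\frac s2\sum K_i^2)$. It is self-adjoint, so it also equals $x\mapsto\E\,wxw^*$. By Proposition \ref{prop:poincare}, its norm on $L^2(\cM)\ominus\bC$ is at most $\exp(-\eps^{6\theta}/2)\leq1-\gamma$. The operator inequality $\sum K_i^2\geq\eps^{1+5\theta}$ passes to $L^2(\cM^\omega)\ominus\bC$, and hence to coarse bimodules by Lemma \ref{lem:popa}. So the same norm bound holds on $L^2(\cM*\cQ)\ominus\bC$.

Next, iterate \eqref{eq:ito} $l_0$ times, starting from $x=Z_b$. This writes $w^*Z_bw$ as a random linear combination of the vectors $K_{i_1}\cdots K_{i_l}Z_b$ with $l\leq2l_0$, plus boundedly many $l_0$-fold iterated integrals. We estimate the latter in mean square. A stochastic integration contributes a factor $s^{1/2}$ and comes with one $K_i$. A time integration contributes a factor $s$ and comes with two. By Proposition \ref{prop:poincare}, each $K_i$ contributes a factor $\lesssim\eps^{1/2}$. Hence, if $y$ is the orthogonal projection of $w^*Z_bw$ onto the span of the above vectors, then
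\[
\E\|w^*Z_bw-y\|_2\lesssim(s\eps)^{l_0/2}\leq\eps^{1/2}.
\]
By \eqref{eq:cond}, $y$ is a sum of boundedly many tame vectors of norm at most $1$. Moreover,
\[
\|[u_a,w^*u_bw]\|_2\leq\|[u_a,w^*Z_bw]\|_2\leq\|[Z_a,y]\|_2+2\|w^*Z_bw-y\|_2 .
\]
So Proposition \ref{prop:moments}(2) gives $\E\|[u_a,w^*u_bw]\|_2\lesssim\eps^{1/4}$. This is less than $n^{-5}/2$, since $n^{-5}\sim\eps^{1/6}$.

Finally, the unitary group of $\cM$ is separable for $\|\cdot\|_2$. So $w$ can be approximated arbitrarily well, in the mean of $\|\cdot\|_2$, by a random unitary which is uniformly distributed on a finite list $(w_j)$, with repetitions allowed. A sufficiently good approximation satisfies (P1) and (P3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Replacing $m$ by $2m$, we may assume that $m$ is even. Choose $q_m$ so that, for $|q|>q_m$, Theorem \ref{thm:P} applies with $n\geq n_m$. By Remark \ref{rem:ultra}, every factor elementarily equivalent to $\Mq*\cQ$ has property $P(m,n)$. By Theorem \ref{thm:criterion}, such a factor has no deformation of order $m$. Proposition \ref{prop:deform} completes the proof.
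\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:free} and \ref{cor:many}]
For $s<\infty$, the factor $L(\bF_s)$ is an amplification of $\cM^{(0)}_2$. So Corollary \ref{cor:free} is the case $m=1$ of the theorem. Given finitely many parameters $q'$, choose $m$ such that $|q'|^{2m}d<1$ for all of them. Every $q$ with $q_m<|q|<1$ then gives a factor $\Mq$ which is not elementarily equivalent to any of the $\cM^{(q')}_d$. Corollary \ref{cor:many} follows by induction.
\end{proof}

\begin{rem}
Together with \cite{GS}, Corollary \ref{cor:free} shows that for each $d\geq2$ the theory of $\Mq$ is constant near $q=0$ and changes on both sides of $0$. Our argument does not locate the transitions, and we have not computed $q_0$. It also does not decide whether $\Mq$ can embed in a free group factor when $|q|>q_0$, because (P3) is needed in the ambient algebra.
\end{rem}

\begin{thebibliography}{99}

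\bibitem{Av} S. Avsec, \emph{Strong solidity of the $q$-Gaussian algebras for all $-1<q<1$}, arXiv:1110.4918.

\bibitem{BCI} R. Boutonnet, I. Chifan and A. Ioana, \emph{$\mathrm{II}_1$ factors with nonisomorphic ultrapowers}, Duke Math. J. 166 (2017).

\bibitem{BKS} M. Bo\.zejko, B. K\"ummerer and R. Speicher, \emph{$q$-Gaussian processes: non-commutative and classical aspects}, Comm. Math. Phys. 185 (1997).

\bibitem{BS1} M. Bo\.zejko and R. Speicher, \emph{An example of a generalized Brownian motion}, Comm. Math. Phys. 137 (1991).

\bibitem{BS2} M. Bo\.zejko and R. Speicher, \emph{Completely positive maps on Coxeter groups, deformed commutation relations, and operator spaces}, Math. Ann. 300 (1994).

\bibitem{Ca} M. Caspers, \emph{On the isomorphism class of $q$-Gaussian $W^*$-algebras for infinite variables}, C. R. Math. Acad. Sci. Paris 361 (2023).

\bibitem{CIK} I. Chifan, A. Ioana and S. Kunnawalkam Elayavalli, \emph{An exotic $\mathrm{II}_1$ factor without property Gamma}, Geom. Funct. Anal. 33 (2023).

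\bibitem{DY} C. Ding and Z. Yang, \emph{Non-isomorphism of $q$-Gaussian von Neumann algebras in infinite variables}, arXiv:2609.07052.

\bibitem{EP} E. Effros and M. Popa, \emph{Feynman diagrams and Wick products associated with $q$-Fock space}, Proc. Natl. Acad. Sci. USA 100 (2003).

\bibitem{FHS} I. Farah, B. Hart and D. Sherman, \emph{Model theory of operator algebras III: elementary equivalence and $\mathrm{II}_1$ factors}, Bull. London Math. Soc. 46 (2014).

\bibitem{GS} A. Guionnet and D. Shlyakhtenko, \emph{Free monotone transport}, Invent. Math. 197 (2014).

\bibitem{KN} M. Kennedy and A. Nica, \emph{Exactness of the Fock space representation of the $q$-commutation relations}, Comm. Math. Phys. 308 (2011).

\bibitem{Ku} A. Kuzmin, \emph{CCR and CAR algebras are connected via a path of Cuntz--Toeplitz algebras}, Comm. Math. Phys. 399 (2023).

\bibitem{MPS} S. Meljanac, A. Perica and D. Svrtan, \emph{The energy operator for a model with a multiparametric infinite statistics}, arXiv:math-ph/0304038.

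\bibitem{No} A. Nou, \emph{Non injectivity of the $q$-deformed von Neumann algebra}, Math. Ann. 330 (2004).

\bibitem{OA} OpenAI, \emph{An isomorphism of the free group factors}, preprint, 2026.

\bibitem{P1} S. Popa, \emph{Free-independent sequences in type $\mathrm{II}_1$ factors and related problems}, Ast\'erisque 232 (1995).

\bibitem{P3} S. Popa, \emph{Strong rigidity of $\mathrm{II}_1$ factors arising from malleable actions of $w$-rigid groups, I}, Invent. Math. 165 (2006).

\bibitem{P2} S. Popa, \emph{On Ozawa's property for free group factors}, Int. Math. Res. Not. (2007).

\bibitem{Re} C. Reutenauer, \emph{Free Lie Algebras}, Oxford University Press, 1993.

\bibitem{Ri} \'E. Ricard, \emph{Factoriality of $q$-Gaussian von Neumann algebras}, Comm. Math. Phys. 257 (2005).

\bibitem{S1} D. Shlyakhtenko, \emph{$A$-valued semicircular systems}, J. Funct. Anal. 166 (1999).

\bibitem{S2} D. Shlyakhtenko, \emph{Some estimates for non-microstates free entropy dimension with applications to $q$-semicircular families}, Int. Math. Res. Not. (2004).

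\bibitem{Za} D. Zagier, \emph{Realizability of a model in infinite statistics}, Comm. Math. Phys. 147 (1992).

\end{thebibliography}

\end{document}
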